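\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shY}{\mathscr{Y}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\Card}{\operatorname{Card}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[$R$-equivalence over henselian fields]
      {$R$-equivalence over henselian fields}
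\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to Koll\'ar's theorem that rationally connected varieties over local fields
have only finitely many $R$-equivalence classes: a henselian field with infinite
residue field that has this finiteness property is a $C_1$-field.
Consequently, the property singles out the local fields among all complete discretely valued fields
whose residue field is not algebraically closed. This holds in every characteristic.
Over such a field, the $R$-equivalence classes of any projective scheme over the residue field
form a quotient of those of a rationally connected variety.
For dense value groups in characteristic zero, finiteness even forces all rationally connected
varieties to have rational points.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In his work on cubic surfaces, Manin \cite{Manin} proposed to group the rational points of a projective variety $X$
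over a field $K$ by means of rational curves. Two points are called \emph{$R$-equivalent} if one can pass
from one to the other along a chain of such curves, all defined over $K$ and linked at rational points.
The resulting set $X(K)/R$ is of particular interest if $X$ is \emph{rationally connected}.
In this paper, that term always includes smooth and projective, and is understood in the separable sense.
Over the algebraic closure such a variety has a single class, so the set $X(K)/R$ is of a purely arithmetical nature.

A fundamental result is \emph{Koll\'ar's Finiteness Theorem} \cite{Kollar 1999}: over a local field, the set $X(K)/R$ is finite
for every rationally connected variety $X$. Let us call a field with this property \emph{$R$-finite}.
Koll\'ar first shows that the classes are open, by an argument that works over any complete valued field,
and then uses the compactness of $X(K)$.

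The goal of this paper is to decide to what extent the theorem survives without compactness.
There are reasons to hope that it does, at least over fields whose arithmetic resembles that of local fields.
For a variety with rationally connected good reduction, the classes are those of the closed fiber \cite{Kollar 2004}.
Moreover, Colliot-Th\'el\`ene, Gille and Parimala \cite{CGP} proved finiteness for connected linear algebraic groups
over fields like $\CC((x))((y))$. The question for rationally connected varieties over such two-dimensional fields
is raised by Colliot-Th\'el\`ene in \cite{CT}, Section 10. In the opposite direction, Koll\'ar \cite{Kollar 2004} found
quartic hypersurfaces over $\RR((t))$ with infinitely many classes.

We shall see that non-compact examples of $R$-finite fields are severely restricted.
By a \emph{henselian field} we mean a field with a non-trivial non-archimedean absolute value,
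whose valuation ring is henselian and whose completion is a separable extension.
Recall that a field is $C_1$ if all forms of degree $d$ in more than $d$ variables have a non-trivial zero.

\begin{maintheorem}[see Thm.\ \ref{finite implies C1}]
Every $R$-finite henselian field with infinite residue field is a $C_1$-field.
\end{maintheorem}

For discrete valuations, this turns Koll\'ar's theorem into a characterization:

\begin{maintheorem}[see Thm.\ \ref{classification}]
Let $K$ be a complete discretely valued field whose residue field is not algebraically closed.
Then $K$ is $R$-finite if and only if it is a local field.
\end{maintheorem}

So finiteness fails over $\CC((x))((y))$, over all higher local fields of dimension at least two,
and also over the unramified $\ZZ_\ell$-extensions of $\QQ_p$. In fact, rational connectedness
puts no upper bound at all on the set of classes:

\begin{maintheorem}[see Thm.\ \ref{realization}]
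Let $K$ be a discretely valued henselian field whose residue field $k$ is not algebraically closed.
For each projective $k$-scheme $Z$ there is a rationally connected variety $X$ over $K$ and
a surjection $X(K)/R\ra Z(k)/R$.
\end{maintheorem}

The construction also shows that Koll\'ar's theorem is not uniform in the local field:
for a fixed threefold, the number of classes can grow exponentially with the degree of an unramified extension
(Corollary \ref{growth}).

It is conjectured that every rationally connected variety over a $C_1$-field has a rational point.
Under the assumption of $R$-finiteness we can prove this in the following case:

\begin{maintheorem}[see Thm.\ \ref{finite implies points}]
Let $K$ be an $R$-finite henselian field of characteristic zero, with dense value group and infinite residue field.
Then every rationally connected variety over $K$ has a rational point.
\end{maintheorem}

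The closest precursor of our method is Koll\'ar's construction in \cite{Kollar 2004}. He degenerates a quartic to
a sum of squares, so that the real points of the closed fiber lie on a subvariety with few rational curves.
This relies on anisotropic forms in many variables over the residue field, and there are none over fields like $\CC((x))$.
We use instead forms that are anisotropic only over $K$, perturb them at a much smaller scale,
and show that the anisotropy persists at all the Gauss norms lying between two rational points of the projective line.
The idea of controlling rational points by pulling back a pencil that has both soluble and insoluble members
occurs, over number fields, in the work of Poonen \cite{Poonen}.

Let me point out what is not done here. The method gives no information on $C_1$-fields,
on global fields, or on henselian fields with dense value group and finite residue field.

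Here is the plan of the paper. Section \ref{recollection} fixes notation and lists the results that we quote.
In Section \ref{confined} we introduce confined morphisms, which carry $R$-equivalence to a prescribed hypersurface over the residue field.
Section \ref{forms} supplies the anisotropic forms. These are used in Section \ref{construction}
to build the varieties needed for the first three theorems. The last theorem is proved in Section \ref{points}.

\section{Recollection: Rational curves and valued fields}
\label{recollection}

Let $Z$ be a projective scheme over a field $F$. The \emph{$R$-equivalence} on $Z(F)$ is the equivalence relation generated
by $\varphi(0)\sim\varphi(\infty)$, where $\varphi:\PP^1_F\ra Z$ runs through all $F$-morphisms.
Note that $Z(F)/R=Z(F)$ if $Z$ is a smooth plane cubic.

A \emph{rationally connected variety} over $F$ is a smooth, projective and geometrically connected $F$-scheme $X$ that
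admits, over the algebraic closure, a morphism $s:\PP^1\ra X$ for which $s^*T_X$ is ample.
We need the following facts:

\medskip
\begin{enumerate}
\item[(RC 1)]
Rational connectedness is an open condition in smooth projective families (\cite{Kollar 1996}, Chapter IV, Theorem 3.11).
\smallskip
\item[(RC 2)]
Let $W$ be a smooth projective variety over an algebraically closed field, and $W\ra\PP^1$ be a morphism
whose general fiber is a rationally connected variety. If there is a section, then there is a section with ample normal bundle.
This is the usual smoothing of combs, which is valid in all characteristics
(\cite{Kollar 1996}, Chapter IV, Theorem 6.10 and its proof; see also \cite{de Jong; Starr}).
\smallskip
\item[(RC 3)]
In every characteristic, a general hypersurface of degree $d\leq m$ in $\PP^m$ is rationally connected (\cite{Chen; Zhu}).
\smallskip
\item[(RC 4)]
In characteristic zero, a smooth projective variety is rationally connected if it admits a surjection onto $\PP^n$ with
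rationally connected general fiber (\cite{GHS}, Corollary 1.3).
\end{enumerate}

\medskip
From now on, $K$ denotes a henselian field in the sense of the introduction. Note that the separability
condition on the completion is automatic if $K$ is complete or has characteristic zero.
We write $\O$ for the valuation ring, $\maxid$ for its maximal ideal, $k$ for the residue field, and
$\Gamma=|K^\times|$ for the value group. The latter is either discrete or dense in $\RR_{>0}$.
A bar indicates reduction modulo $\maxid$. Vectors carry the maximum norm $\|z\|=\max|z_i|$.
Representing a point by a vector of norm one and reducing the entries, we get the \emph{reduction map}
$$
\rho:\PP^n(K)\lra\PP^n(k).
$$
For each $K$-scheme of finite type, the set of rational points is endowed with the topology coming from the absolute value.
Besides Hensel's Lemma, we shall use:

\medskip
\begin{enumerate}
\item[(H 1)]
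If $X$ is smooth over $K$ and $X^\circ\subset X$ is a dense open subscheme, then $X^\circ(K)$ is dense in $X(K)$.
This is a consequence of the Implicit Function Theorem (\cite{GGMB}, Section 3).
\smallskip
\item[(H 2)]
If $X\ra Y$ is a proper morphism between $K$-schemes of finite type, then the image of $X(K)$ in $Y(K)$ is closed
(\cite{Moret-Bailly}, Theorem 1.3).
\smallskip
\item[(H 3)]
If $\Gamma$ is discrete and $k$ is algebraically closed, then $K$ is a $C_1$-field
(\cite{Lang}; see also \cite{Serre}, Chapter II, \S 3.3).
\end{enumerate}

\medskip
Let $u$ be an indeterminate. For each real number $r>0$, the \emph{Gauss norm}
$$
\Big|\sum_j a_ju^j\Big|_r=\max_j|a_j|r^j
$$
is multiplicative on $K[u]$, and thus extends to an absolute value on $K(u)$. We write $\|\cdot\|_r$ for the corresponding
maximum norm on vectors. For a fixed argument, both depend continuously on $r$.

\section{Confined morphisms}
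\label{confined}

Throughout this section, we fix a form $f\in\O[z_0,\ldots,z_n]$ of degree $a\geq 1$, and
denote by $Z\subset\PP^n_k$ the zero scheme of $\bar{f}$.

Any morphism $\PP^1_K\ra\PP^n_K$ is represented by a non-zero vector
$$
\varphi=\sum_j\varphi_ju^j\in K[u]^{n+1},\qquad\varphi_j\in K^{n+1}.
$$
Its values at $0$ and $\infty$ are given by the lowest and the highest non-zero coefficient.
The quotient $|f(\varphi)|_r/\|\varphi\|_r^a$ is at most one, and does not depend on the choice of the vector.

\begin{definition}
Let $X$ be a projective $K$-scheme. A morphism $p:X\ra\PP^n_K$ is called \emph{confined by $f$} if
there is a real number $\epsilon<1$ with the following property: for every morphism $\PP^1_K\ra X$, the vector
$\varphi$ representing its composition with $p$ satisfies
\begin{equation}
\label{confinement}
|f(\varphi)|_r\leq\epsilon\,\|\varphi\|_r^a\qquad\text{for all $r>0$.}
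\end{equation}
\end{definition}

Applying this to constant morphisms, we see that $\rho\circ p$ then maps $X(K)$ to $Z(k)$.
The following is a variant of the specialization of $R$-equivalence, due to Madore \cite{Madore} and
Koll\'ar \cite{Kollar 2004}. It requires no model for $X$.

\begin{proposition}
\label{specialization}
If $p:X\ra\PP^n_K$ is confined by $f$, then $\rho\circ p$ induces a map
$$
X(K)/R\lra Z(k)/R.
$$
\end{proposition}

\proof
Let $\varphi=\sum\varphi_ju^j$ be a non-zero vector satisfying (\ref{confinement}). We have to show that the
reductions of its lowest and its highest non-zero coefficient are $R$-equivalent on $Z$. Put
$$
J(r)=\left\{j\mid \|\varphi_j\|r^j=\|\varphi\|_r\right\}.
$$
As a function of $\log r$, the expression $\log\|\varphi\|_r$ is convex and piecewise linear, with left slope $\min J(r)$ and right
slope $\max J(r)$. If there is no break point, then $\varphi$ is a monomial and there is nothing to prove.
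Otherwise let $r_1<\ldots<r_s$ be the break points. Then $\min J(r_1)$ is the lowest and $\max J(r_s)$ is the highest
index of a non-zero coefficient, and $\max J(r_i)=\min J(r_{i+1})$.
So it suffices to fix one break point $r$, and to connect $\rho(\varphi_j)$ with $\rho(\varphi_{j'})$ inside $Z$, where
$j=\min J(r)$ and $j'=\max J(r)$.

For each $l\in J(r)$ we have $r^{l-j}\in\Gamma$. Since $j'>j$, the class of $r$ in $\RR_{>0}/\Gamma$ has finite order $e$,
and every $l\in J(r)$ is of the form $j+ei$ with $i\geq 0$. Choose $b,c\in K$ with $|b|=\|\varphi_j\|$ and $|c|=r^e$.
Let $\tau$ be the class of $u^e/c$ in the residue field of $K(u)$ with respect to $|\cdot|_r$.
By the definition of the Gauss norm, $\tau$ is transcendental over $k$.
The vector $\psi=\varphi/(bu^j)$ has $\|\psi\|_r=1$, and its reduction is
$$
\bar{\psi}=\sum_{j+ei\in J(r)}\overline{(c^i\varphi_{j+ei}/b)}\cdot\tau^i\in k[\tau]^{n+1}.
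$$
All the coefficient vectors in this sum are non-zero. Hence $\bar{\psi}$ defines a morphism $\PP^1_k\ra\PP^n_k$ that
sends $0$ to $\rho(\varphi_j)$ and $\infty$ to $\rho(\varphi_{j'})$.
Inequality (\ref{confinement}) gives $|f(\psi)|_r<1$, that is, $\bar{f}(\bar{\psi})=0$. So this morphism factors over $Z$.
\qed

\medskip
For dense value groups, confinement can be checked on rational points:

\begin{proposition}
\label{criterion}
Suppose $\Gamma$ is dense. Let $p:X\ra\PP^n_K$ be a morphism from a projective $K$-scheme, and assume that there is some $\epsilon<1$ so that
$|f(z)|\leq\epsilon\|z\|^a$ for all vectors $z$ representing points of $p(X(K))$. Then $p$ is confined by $f$.
\end{proposition}

\proof
Let $\varphi$ represent the composition of some morphism $\PP^1_K\ra X$ with $p$. By assumption,
$|f(\varphi(u_0))|\leq\epsilon\|\varphi(u_0)\|^a$ for all $u_0\in K$. Applying the lemma below to $f(\varphi)$ and the entries of $\varphi$, we obtain
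(\ref{confinement}) for all but finitely many $r\in\Gamma$. These radii are dense, and the inequality extends to all $r>0$ by continuity.
\qed

\begin{lemma}
\label{attained}
Let $g\in K[u]$. For all but finitely many $r\in\Gamma$, we have $|g(u_0)|=|g|_r$ for every $u_0\in K$ with $|u_0|=r$.
\end{lemma}

\proof
Write $g=\sum a_ju^j$. With finitely many exceptions for $r$, the non-zero numbers among the $|a_j|r^j$ are pairwise different.
The ultrametric inequality for $g(u_0)$ is then an equality.
\qed

\medskip
Note that Proposition \ref{criterion} is false for discrete value groups. Take $X=\PP^1_K$ and $f=z_0z_1$, and let $p$ be given by
$(u^2:\pi)$, where $\pi$ is a uniformizer. The assumption holds with $\epsilon=|\pi|$, yet the images of $0$ and $\infty$
reduce to the two different points of $Z$. The curve escapes at the radius $|\pi|^{1/2}$, which is invisible to rational points.

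\section{Uniformly anisotropic forms}
\label{forms}

The preceding example shows that we need forms whose anisotropy is visible at all radii.

\begin{definition}
A form $\Phi\in\O[w_0,\ldots,w_m]$ of degree $d$ is called \emph{uniformly anisotropic}, with constant $0<\eta\leq 1$, if
\begin{equation}
\label{uniform}
|\Phi(w)|_r\geq\eta\,\|w\|_r^d
\end{equation}
holds for all $w\in K[u]^{m+1}$ and all $r>0$.
\end{definition}

By continuity, it is enough to verify (\ref{uniform}) for a dense set of radii, and this set may depend on $w$.
We start with discrete value groups, where a classical form has the desired property.

\begin{proposition}
\label{discrete forms}
Suppose $\Gamma$ is discrete, and let $\pi\in\O$ be a uniformizer. Let $k\subset k'$ be a field extension of finite degree $d\geq 2$,
and $\nu\in\O[w_0,\ldots,w_{d-1}]$ be a form of degree $d$ lifting the norm form of $k'$ with respect to some basis. Then
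$$
\Phi=\nu(w_0,\ldots,w_{d-1})+\pi w_d^d
$$
is uniformly anisotropic, with constant $\eta=|\pi|$.
\end{proposition}

\proof
Since $\Gamma$ is countable, we may restrict to radii $r$ that have infinite order in $\RR_{>0}/\Gamma$.
Write $w=(x,w_d)$, with $x=\sum x_ju^j$ and $x_j\in K^d$. We claim that $|\nu(x)|_r=\|x\|_r^d$.
To see this we may assume $x\neq 0$. By the choice of $r$, there is exactly one index $j$ with $\|x_j\|r^j=\|x\|_r$. Hence
$$
|\nu(x)-\nu(x_j)u^{dj}|_r<\|x\|_r^d.
$$
Moreover $|\nu(x_j)|=\|x_j\|^d$, because the norm form has only the trivial zero over $k$. The claim follows.

The value group of $|\cdot|_r$ is the direct product of $\Gamma$ and $r^\ZZ$, and $|\pi|$ is not a $d$-th power in this group.
Thus the numbers $\|x\|_r^d$ and $|\pi||w_d|_r^d$ are different, unless both vanish. We conclude that
$$
|\Phi(w)|_r=\max\left(\|x\|_r^d,\,|\pi||w_d|_r^d\right)\geq|\pi|\,\|w\|_r^d.
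$$
\qed

\medskip
For dense value groups, uniformity comes for free:

\begin{proposition}
\label{dense forms}
Suppose $\Gamma$ is dense. Then every form $\Phi\in\O[w_0,\ldots,w_m]$ without non-trivial zero over $K$ is uniformly anisotropic.
\end{proposition}

\proof
Let $d$ be the degree. Applying (H 2) to the universal hypersurface, we see that the forms of degree $d$ having a non-trivial zero constitute
a closed set. So there is some $0<\eta\leq 1$ such that no form whose coefficients differ from those of $\Phi$ by less than $\eta$ has
a non-trivial zero. Let $c\in K^{m+1}$ be a non-zero vector, say with $\|c\|=|c_i|$. The form
$\Phi-\Phi(c)c_i^{-d}w_i^d$ vanishes at $c$, and therefore
$$
|\Phi(c)|\geq\eta\,\|c\|^d.
$$
Now let $w\in K[u]^{m+1}$. Applying Lemma \ref{attained} to $\Phi(w)$ and the entries of $w$, we get (\ref{uniform}) for all but finitely
many $r\in\Gamma$, and this suffices.
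\qed

\begin{corollary}
\label{forms exist}
If $K$ is not a $C_1$-field, there is a uniformly anisotropic form of some degree $d\geq 2$ in more than $d$ variables.
\end{corollary}

\proof
If $\Gamma$ is dense, scale a form violating the $C_1$-condition so that its coefficients lie in $\O$, and use Proposition \ref{dense forms}.
If $\Gamma$ is discrete, then $k$ is not algebraically closed by (H 3), and Proposition \ref{discrete forms} applies.
\qed

\section{Construction of varieties with many classes}
\label{construction}

We now perturb a uniformly anisotropic form, in a way that depends on a point of $\PP^n$. The construction starts from the following data:
a uniformly anisotropic form $\Phi\in\O[w_0,\ldots,w_m]$ with constant $\eta$ and degree $2\leq d\leq m$,
two forms $f,h\in\O[z_0,\ldots,z_n]$ of the same degree $a\geq 1$ with $n\geq 1$, and a scalar $t\in K$ with $0<|t|<\eta$.
Consider the bihomogeneous forms $\Psi\in\O[z,w]$ of bidegree $(a,d)$ with
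\begin{equation}
\label{congruence}
\Psi\equiv h(z)\,w_0^{d-1}w_1\mod\maxid.
\end{equation}
Each of them defines a closed subscheme $X\subset\PP^n_K\times\PP^m_K$, by the equation
\begin{equation}
\label{equation}
f(z)\,\Phi(w)+t\,\Psi(z,w)=0.
\end{equation}
Let $p:X\ra\PP^n_K$ be the first projection.

\begin{proposition}
\label{arithmetic properties}
For every such $\Psi$, the following holds:
\begin{enumerate}
\item[(i)] The morphism $p$ is confined by $f$.
\item[(ii)] If $z\in K^{n+1}$ satisfies $\|z\|=|h(z)|=1$ and $|f(z)|<|t|$, then the corresponding point lies in $p(X(K))$.
\end{enumerate}
\end{proposition}

\proof
A morphism $\PP^1_K\ra X$ is represented by non-zero vectors $\varphi\in K[u]^{n+1}$ and $w\in K[u]^{m+1}$ that satisfy (\ref{equation}).
For every radius $r$ we get
$$
|f(\varphi)|_r\cdot\eta\,\|w\|_r^d\leq|f(\varphi)\Phi(w)|_r=|t\,\Psi(\varphi,w)|_r\leq|t|\,\|\varphi\|_r^a\,\|w\|_r^d.
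$$
This is (\ref{confinement}), with $\epsilon=|t|/\eta<1$.

Now let $z$ be as in (ii). The fiber of $p$ is defined by the form $t^{-1}f(z)\Phi(w)+\Psi(z,w)$.
This has coefficients in $\O$, and its reduction is a non-zero multiple of $w_0^{d-1}w_1$.
The zero $(1:0:\ldots:0)$ of the reduction is non-singular, so it lifts to $K$ by Hensel's Lemma.
\qed

\begin{proposition}
\label{geometric properties}
One may choose $\Psi$ so that $X$ is a rationally connected variety of dimension $n+m-1$.
\end{proposition}

\proof
Fix a line $L\subset\PP^n_K$ and a rational point $o\in L$. Consider the following three conditions on a
form of bidegree $(a,d)$: it defines a smooth hypersurface in $\PP^n\times\PP^m$, it defines a smooth hypersurface
in $L\times\PP^m$, and it defines a rationally connected hypersurface in $\{o\}\times\PP^m$.
Each of them holds on a non-empty Zariski open subset in the space of forms, by Bertini's Theorem together with (RC 1) and (RC 3).
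The forms $f\Phi+t\Psi$, with $\Psi$ subject to (\ref{congruence}), fill an open ball, which is Zariski dense.
So we may choose $\Psi$ such that all three conditions hold.

Then $X$ is smooth of dimension $n+m-1$. Being an ample divisor, it is geometrically connected.
We now pass to the algebraic closure of $K$. The morphism $p^{-1}(L)\ra L$ has a section, by Tsen's Theorem and $d\leq m$.
Its general fiber is rationally connected, so (RC 2) yields a section $s$ with ample normal bundle $N$.
Since $p^{-1}(L)$ is smooth, the fibers of $p$ are smooth hypersurfaces at the points of $s(L)$, and thus $p$ is smooth
at these points. We obtain an exact sequence
$$
0\lra N\lra s^*T_X\lra T_{\PP^n}|L\lra 0.
$$
The outer terms are ample, hence so is $s^*T_X$.
\qed

\medskip
It remains to choose the form $f$. For our main result a cubic suffices.

\begin{theorem}
\label{finite implies C1}
Suppose that the residue field $k$ is infinite and that $K$ is not a $C_1$-field.
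Then there is a rationally connected variety $X$ over $K$ for which $X(K)/R$ is infinite.
If $\Gamma$ is discrete and $k$ has an extension of degree $d\geq 2$, one may achieve $\dim(X)=d+1$.
\end{theorem}

\proof
Choose $\Phi$ as in Corollary \ref{forms exist}, or as in Proposition \ref{discrete forms} for the second assertion.
By Lemma \ref{cubic} below, there is a smooth cubic curve $Z\subset\PP^2_k$ with infinitely many rational points.
Let $f\in\O[z_0,z_1,z_2]$ be a cubic form lifting its equation, set $h=z_0^3$, and pick $t$ with $0<|t|<\eta$.
Let $X$ be the rationally connected variety from Proposition \ref{geometric properties}. Its dimension is $m+1$.
Propositions \ref{arithmetic properties} and \ref{specialization} give a map
\begin{equation}
\label{map to cubic}
X(K)/R\lra Z(k)/R=Z(k).
\end{equation}
Consider a point of $Z(k)$ outside the line $z_0=0$. By Hensel's Lemma, it lifts to a vector $z\in\O^3$ with $f(z)=0$ and $|z_0|=1$.
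According to Proposition \ref{arithmetic properties}, the point lies in the image of (\ref{map to cubic}).
So this image misses at most three elements of $Z(k)$, and is therefore infinite.
\qed

\medskip
The argument relied on the following well-known fact:

\begin{lemma}
\label{cubic}
Over every infinite field $k$ there is a smooth plane cubic with infinitely many rational points.
\end{lemma}

\proof
In characteristic zero, take the elliptic curve $y^2=x^3-2$, on which $(3,5)$ has infinite order.
In characteristic $p>0$, choose an elliptic curve $E$ over $\FF_p$. If $k$ is algebraic over $\FF_p$, it contains arbitrarily large
finite fields, and $E(k)$ is infinite by the Hasse bound. Otherwise $k$ contains a rational function field $\FF_p(s)$.
Identify the latter with the function field of $E/\{\pm1\}$, and let $E'$ be the twist of $E$ by the separable quadratic extension
$\FF_p(s)\subset\FF_p(E)$. The $\FF_p(s)$-points of $E'$ correspond to the morphisms $E\ra E$ that commute with the sign involution.
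These include multiplication by every integer.
\qed

\medskip
Combining our result with Koll\'ar's, we arrive at the promised characterization of local fields:

\begin{theorem}
\label{classification}
Suppose that $K$ is complete and discretely valued, and that $k$ is not algebraically closed. Then the following are equivalent:
\begin{enumerate}
\item[(i)] The set $X(K)/R$ is finite for every rationally connected variety $X$ over $K$.
\item[(ii)] The residue field $k$ is finite, that is, $K$ is a local field.
\end{enumerate}
\end{theorem}

\proof
The implication (ii)$\Rightarrow$(i) is \cite{Kollar 1999}, Corollary 1.5. By Proposition \ref{discrete forms}, the field $K$ is not $C_1$.
So (i)$\Rightarrow$(ii) follows from Theorem \ref{finite implies C1}.
\qed

\medskip
If $k$ is infinite and has a quadratic extension, as for $K=\CC((x))((y))$, condition (i) already fails for a conic bundle over the plane.
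Since $C_1$-fields have trivial Brauer group, Theorem \ref{finite implies C1} also applies to each algebraic extension of $\QQ_p$ with infinite residue field
and non-zero Brauer group, for example to the unramified $\ZZ_\ell$-extensions.
At finite level, this takes the following form:

\begin{corollary}
\label{growth}
Let $K$ be a local field with residue field $\FF_q$, and $K_e$ be its unramified extension of degree $e$.
There is a rationally connected threefold $X$ over $K$ such that
$$
\Card\left(X(K_e)/R\right)\geq q^e-2q^{e/2}-2\qquad\text{for all odd $e\geq 1$.}
$$
\end{corollary}

\proof
Perform the construction in the proof of Theorem \ref{finite implies C1} with an arbitrary smooth cubic $Z$ over $\FF_q$, the form $\Phi$
attached to $k'=\FF_{q^2}$, and $t=\pi^2$. For odd $e$, the algebra $k'\otimes_k\FF_{q^e}$ is a field and $\pi$ remains a uniformizer.
Thus $\Phi$ is uniformly anisotropic over $K_e$, with the same constant, and Proposition \ref{arithmetic properties} applies to
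$X\otimes K_e$. As before, we get a map $X(K_e)/R\ra Z(\FF_{q^e})$ that misses at most three points. Now use the Hasse bound.
\qed

\medskip
In contrast, a variety with rationally connected good reduction has a single class over $K_e$ for all large $e$, by the results
of Koll\'ar and Szab\'o \cite{Kollar; Szabo}.

For discrete value groups, the cubic can be replaced by any projective scheme, without assumptions on smoothness or liftability:

\begin{theorem}
\label{realization}
Suppose that $\Gamma$ is discrete and that $k$ is not algebraically closed. For each projective $k$-scheme $Z$, there is a
rationally connected variety $X$ over $K$ and a surjection $X(K)/R\ra Z(k)/R$.
\end{theorem}

\proof
Realize $Z$ inside some $\PP^n_k$, $n\geq 1$ as the zero scheme of forms $g_1,\ldots,g_s$ of a common degree $b\geq 1$.
After repeating equations, we may assume $s\geq n+1$. Substituting a norm form into itself sufficiently often, and then setting superfluous
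variables to zero, we find a form $\mu$ in $s$ variables with only the trivial zero over $k$. Looking at leading coefficients,
one sees that it also has only the trivial zero over the rational function field $k(\tau)$.
Hence the zero scheme $Z'$ of any positive power of $\mu(g_1,\ldots,g_s)$ has the same points as $Z$ with values in $k$ and in $k(\tau)$.
It follows that $Z'(k)/R=Z(k)/R$.

Let $f_0,h_0\in\O[z_0,\ldots,z_n]$ be forms lifting $\mu(g_1,\ldots,g_s)$ and $\mu(z_0,\ldots,z_n,0,\ldots,0)$, respectively.
Then $f=f_0^3$ and $h=h_0^{3b}$ have the same degree. Take $\Phi$ from Proposition \ref{discrete forms} and $t=\pi^2$, and let
$X$ be as in Proposition \ref{geometric properties}. Propositions \ref{arithmetic properties} and \ref{specialization} yield a map
$X(K)/R\ra Z(k)/R$. If $z\in\O^{n+1}$ is a vector of norm one that reduces to a point of $Z(k)$, then $|h(z)|=1$ and
$|f(z)|\leq|\pi|^3<|t|$. So the map is surjective, by part (ii) of Proposition \ref{arithmetic properties}.
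\qed

\section{Finiteness and existence of points}
\label{points}

So far, we started from a hypersurface without rational points and deformed it into one that has a point.
An arbitrary rationally connected variety may be rigid, so this is no longer possible. Its powers, however, always have
non-trivial twisted forms, which can be put into a family by Weil restriction.

\begin{lemma}
\label{Weil restriction}
Let $Y$ be a rationally connected variety over a field $F$ of characteristic zero, with $Y(F)=\emptyset$.
Then there is an open subscheme $U\subset\AA^1_F$ containing $0$ and $1$, and a smooth projective morphism $\shY\ra U$ with
rationally connected fibers, such that $\shY_0(F)=\emptyset$ and $\shY_1(F)\neq\emptyset$.
\end{lemma}

\proof
Choose a finite extension $F\subset F'$ with $Y(F')\neq\emptyset$, say of degree $e$. Let $P_1\in F[T]$ be the minimal polynomial of a
primitive element, and $P_0=(T-1)\cdots(T-e)$. The polynomial
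$$
P=(1-\lambda)P_0+\lambda P_1\in F[\lambda][T]
$$
is monic in $T$. Let $U$ be the open subscheme of the $\lambda$-line on which its discriminant is invertible. It contains $0$ and $1$,
and $P$ defines a finite \'etale covering $U'\ra U$. The Weil restriction $\shY=\Res_{U'/U}(Y\times U')$ is quasiprojective over $U$,
and \'etale locally isomorphic to $Y^e\times U$. It is therefore smooth and projective, with rationally connected fibers.
Finally, $\shY_0=Y^e$ and $\shY_1(F)=Y(F')$.
\qed

\begin{theorem}
\label{finite implies points}
Suppose that $K$ has characteristic zero, that $\Gamma$ is dense, and that $k$ is infinite.
If $K$ is $R$-finite, then every rationally connected variety over $K$ has a rational point.
\end{theorem}

\proof
Suppose that some rationally connected variety has no rational point, and let $\shY\ra U$ be the family attached to it in
Lemma \ref{Weil restriction}. By (H 2), the image of $\shY(K)$ is closed in $U(K)$. It does not contain $0$, so there is some $0<\eta\leq 1$ with
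\begin{equation}
\label{bounded below}
|\lambda|\geq\eta\qquad\text{whenever $\lambda\in U(K)$ and $\shY_\lambda(K)\neq\emptyset$.}
\end{equation}
Pick $t\in K$ with $0<|t|<\eta$. Using Lemma \ref{cubic}, choose a cubic form $f\in\O[z_0,z_1,z_2]$ whose reduction defines
a smooth curve $Z$ with $Z(k)$ infinite. Consider the rational function
$$
\lambda=\frac{tz_0^3}{f+tz_0^3}
$$
on $\PP^2_K$, and let $V\subset\PP^2_K$ be the open subscheme on which the denominator does not vanish and $\lambda$ takes values in $U$.
It contains the locus $f=0$, $z_0\neq 0$, where $\lambda=1$.
The fiber product $X^\circ=\shY\times_UV$ is smooth, quasiprojective and geometrically connected.
By resolution of singularities, it is a dense open subscheme of a smooth projective variety $X$ on which the projection
to $V$ extends to a morphism $p:X\ra\PP^2_K$. Since $X^\circ$ is proper over $V$, we have $X^\circ=p^{-1}(V)$.
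According to (RC 4), the variety $X$ is rationally connected.

We next check that $p$ is confined by $f$. Let $z$ be a vector of norm one that represents a point of $p(X^\circ(K))$. From (\ref{bounded below}) we get
$$
\eta\,|f(z)+tz_0^3|\leq|tz_0^3|\leq|t|,
$$
and therefore $|f(z)|\leq\epsilon$, where $\epsilon=|t|/\eta<1$. This is a closed condition, so by (H 1) it holds on all of $p(X(K))$.
Thus Proposition \ref{criterion} applies.

Proposition \ref{specialization} now gives a map $X(K)/R\ra Z(k)$. Each point of $Z(k)$ outside the line $z_0=0$ lifts to a zero of $f$
with $z_0\neq 0$, and the fiber of $p$ over such a zero is $\shY_1$, which has a rational point.
So the image of our map is infinite, and $K$ is not $R$-finite.
\qed

\medskip
This has a consequence for fields that carry no valuation:

\begin{corollary}
\label{Puiseux}
Let $F$ be a field of characteristic zero. If the field of Puiseux series $K=\bigcup_{e\geq 1}F((s^{1/e}))$ is $R$-finite,
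then every rationally connected variety over $F$ has a rational point.
\end{corollary}

\proof
Let $Y$ be such a variety. The theorem gives a $K$-valued point, and this reduces to an $F$-valued point because $Y$ is projective.
\qed

\medskip
Colliot-Th\'el\`ene also asks whether $R$-equivalence is trivial for rationally connected varieties over $C_1$-fields (\cite{CT}, Section 10).
If a field of characteristic zero is \emph{stably $C_1$} in the sense of Gambardella and Kartas \cite{Gambardella; Kartas},
then its field of Puiseux series is $C_1$. By Corollary \ref{Puiseux}, a positive answer to that question, even with ``finite'' in place of ``trivial'',
would thus prove the existence of rational points on rationally connected varieties over all stably $C_1$ fields of characteristic zero.
I do not know whether the converse of Theorem \ref{finite implies points} holds.

\end{document}
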